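\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\begin{document}

\title{\textbf{Components of spaces of stability conditions\\ and Galois conjugation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of Bridgeland stability conditions on a very general quintic threefold has infinitely many connected components. The same happens in every birational class of dimension at least three, and there is a Fano variety whose space of stability conditions remains disconnected modulo autoequivalences.
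\end{abstract}

\tableofcontents

\section{Introduction}

For a smooth projective complex variety $X$, the numerical stability conditions on the bounded derived category $D(X)$ form a complex manifold $\Stab(X)$, on which the autoequivalences of $D(X)$ act (see \cite{br1}). Its global topology is poorly understood. It is connected when $X$ is a curve (see \cite{br1,ok,ma}), and its analogue for a generic analytic K3 surface is connected too (see \cite{hms}). For a projective K3 surface, Bridgeland conjectures that every autoequivalence preserves the component containing the geometric stability conditions (see \cite[Conj. 1.2]{br2}). Examples of this kind led to the expectation that a non-empty space of stability conditions is connected, and even contractible (see for instance the introduction of \cite{qw}). Connectedness is known to fail for some triangulated categories of other origins (see \cite{mp,chs}), but we know of no earlier counterexample among smooth projective varieties. In this paper we show that it fails in every dimension at least three.

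We write $N(X)$ for the numerical Grothendieck group. For a quotient lattice $\Lambda$ of $N(X)$, we write $\Stab_\Lambda(X)$ for the space of stability conditions having the support property with respect to $\Lambda$, so that $\Stab(X)=\Stab_{N(X)}(X)$. We prove the following.

\begin{thm}\label{ti}
\begin{enumerate}
\item Let $Y\subset\PP^4$ be a very general quintic threefold. Then $\Stab(Y)$ has infinitely many connected components. The spherical twist along a line of $Y$ never preserves the component containing the stability conditions of \cite{li1}.
\item Every smooth projective variety of dimension at least three has a smooth iterated blow-up $\widetilde X$ such that $\Stab_\Lambda(\widetilde X)$ has infinitely many connected components, for a suitable $\Lambda$. For projective space one can take $\Lambda=N(\widetilde X)$.
\item There is a smooth Fano fivefold $V$ such that $\Stab(V)/\Aut\,D(V)$ is disconnected.
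\end{enumerate}
\end{thm}

We do not describe any of these components. We distinguish them by their fields of definition. A stability condition depends only on the triangulated structure of $D(X)$, so if $X$ is defined over a subfield $K\subset\C$ then $\Aut(\C/K)$ acts on $\Stab(X)$. An automorphism that is trivial on $N(X)$ and fixes one stability condition fixes its whole component pointwise (see Prop. \ref{pfix}). By spreading out objects over algebraic varieties we show that this action factors through the Galois group of $\overline K/K$ when $K$ is countable (see Theorem \ref{talg}). We then take disjoint, conjugate and numerically equivalent subvarieties, each of which defines a twist functor. Twisting an invariant stability condition by unequal amounts along these subvarieties destroys its invariance, and so moves it to another component (see Prop. \ref{pcrit}). On the quintic the subvarieties are the lines (see Prop. \ref{pquintic}). On an arbitrary variety we create them by three blow-ups (see Prop. \ref{pbir}).

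The fixed loci of finite group actions on spaces of stability conditions are studied in \cite{po,mms}, and the fact that numerically trivial actions fix whole components is used in \cite{de}. Galois actions on stability conditions appear in \cite{so}. Theorem \ref{talg} is an analogue, for field automorphisms, of Polishchuk's theorem on invariance under connected algebraic groups (see \cite[\S 3.5]{po}), and it rests on the same openness property, due to Abramovich and Polishchuk. Our method gives no example among surfaces, and it says nothing about the contractibility of each individual component. \\

There are four further sections and two appendices. Section 2 collects what we need about stability conditions, and Section 3 what we need about twist functors. Their content is essentially known, and a reader familiar with the subject may go directly to Section 4, which treats the action of the automorphisms of $\C$. Section 5 contains the proof of Theorem \ref{ti}.

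Appendix A gives a variant of the construction with no field automorphisms. It shows that tensoring by a torsion line bundle need not fix a numerical stability condition. Appendix B proves the elementary form of gluing that we use.

\section{Recollections on stability conditions}

In this section we fix notation, and recall how stability conditions behave under symmetries and in families. Varieties are connected and, except for parameter spaces, smooth and projective over $\C$. All functors between derived categories are derived.

\subsection{Spaces of stability conditions}

Let $v:N(X)\to\Lambda$ be a surjection onto a free abelian group, and choose a norm on $\Lambda\otimes\mathbb R$. A point of $\Stab_\Lambda(X)$ is a stability condition $\sigma=(Z,\cP)$ in the sense of \cite{br1}, such that $Z$ factors through $v$, and such that $\|v(E)\|\leq C|Z(E)|$ for some constant $C$ and all semistable objects $E$. Here $\cP(\phi)$ is the category of semistable objects of phase $\phi$. We write $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ for the largest and smallest phases in the Harder--Narasimhan filtration of $E\neq0$.

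The topology of $\Stab_\Lambda(X)$ is defined by the central charge together with the distance between slicings
$$d(\sigma,\tau)=\sup_{E\neq0}\max\big(|\phi^+_\sigma(E)-\phi^+_\tau(E)|,\ |\phi^-_\sigma(E)-\phi^-_\tau(E)|\big)\in[0,\infty].$$
We use two results of Bridgeland.

\begin{thm}\label{tbr}{(See \cite[Lem. 6.4, Thm. 7.1]{br1} and \cite{ba})}
\begin{enumerate}
\item If $\sigma$ and $\tau$ have the same central charge and $d(\sigma,\tau)<1$, then $\sigma=\tau$.
\item The map $\Stab_\Lambda(X)\to\Hom(\Lambda,\C)$ given by the central charge is a local homeomorphism.
\end{enumerate}
\end{thm}

We also need the standard fact that a bound on phases gives a bound on cohomological degrees.

\begin{lem}\label{lbound}
Let $\sigma$ be a stability condition on $X$, and let $a\leq b$ be real numbers. There is an integer $m$ such that every object with phases in $[a,b]$ has its cohomology sheaves in degrees $[-m,m]$.
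\end{lem}

\textit{Proof:} Let $n=\dim X$. Choose a finite morphism $f:X\to\PP^n$, and put $B=\bigoplus_{j=0}^nf^*\OO(j)$. Let $E$ have phases in $[a,b]$. Then $\Hom(B,E[i])=0$ when $b+i<\phi^-(B)$. By Serre duality this group also vanishes when $a+i>\phi^+(B\otimes\omega_X[n])$. So the complexes $R\Hom(\OO(j),f_*E)$, for $0\leq j\leq n$, have their cohomology in a finite range of degrees independent of $E$.

By Beilinson's resolution of the diagonal \cite{be}, $f_*E$ is an iterated extension of the objects
$$R\Hom(\OO(j),f_*E)\otimes\Omega^j_{\PP^n}(j)[j],\qquad 0\leq j\leq n.$$
Its cohomology sheaves therefore lie in a finite range independent of $E$. The same holds for $E$, because $f_*$ is exact and faithful on sheaves. \hfill $\Box$ \\

\subsection{Symmetries}

\begin{df}\label{dsym}
A \emph{symmetry} of $D(X)$ is an exact autoequivalence that is semilinear with respect to some automorphism of the field $\C$. It is \emph{numerically trivial} if it induces the identity of $N(X)$.
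\end{df}

A symmetry $g$ preserves the dimensions of spaces of morphisms, so it does act on $N(X)$. It acts on stability conditions by
$$g(Z,\cP)=(Z\circ g^{-1},g(\cP)).$$
This action preserves $d$, and it depends only on the effect of $g$ on isomorphism classes of objects. If $g$ preserves the kernel of $v$, it induces a homeomorphism of $\Stab_\Lambda(X)$. We keep the notation $\Aut\,D(X)$ for the group of $\C$-linear exact autoequivalences.

Suppose that $X$ is given with a model over a subfield $K\subset\C$. Every $h\in\Aut(\C/K)$ then defines a symmetry
$$E\longmapsto E^h:=E\otimes_{\C,h}\C.$$
These symmetries commute with direct and inverse images by morphisms defined over $K$, and with tensor products by line bundles defined over $K$.

\begin{prop}\label{pfix}
The fixed locus in $\Stab_\Lambda(X)$ of a numerically trivial symmetry $g$ is a union of connected components.
\end{prop}

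\textit{Proof:} Suppose that $d(\sigma,\tau)<1/2$ and $g\sigma=\sigma$. Then
$$d(\tau,g\tau)\leq d(\tau,\sigma)+d(g\sigma,g\tau)<1.$$
Since $\tau$ and $g\tau$ have the same central charge, they are equal by Theorem \ref{tbr} (1). Two points at distance less than $1/2$ are thus either both fixed or both not fixed. So the fixed locus is open and closed. \hfill $\Box$ \\

\subsection{Families of objects}

Let $S$ be a smooth affine complex variety. For $\cE\in D(X\times S)$ and $s\in S(\C)$, we write $\cE_s\in D(X)$ for the derived fibre.

\begin{thm}\label{tap}{(See \cite[\S\S 2--3]{ap}, in particular Prop. 3.3.2, and \cite{po})}
Let $(D^{\leq0},D^{\geq0})$ be a bounded t-structure on $D(X)$ with noetherian heart $\cA$. If $\cE_{s_0}\in\cA$, then $\cE_s\in D^{\leq0}$ for all $s$ in a Zariski neighbourhood of $s_0$.
\end{thm}

In the terms of \cite{ap}, the open heart property puts $\cE$ in the heart of the constant family of t-structures over a neighbourhood of $s_0$, and restriction to a fibre is right t-exact.

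We call a real number $a$ a \emph{rational phase} if $e^{i\pi a}$ is a positive real multiple of an element of $\Q(i)$. Rational phases are dense in $\mathbb R$.

\begin{lem}\label{lopen}
Let $\sigma\in\Stab_\Lambda(X)$ have central charge with values in $\Q(i)$, and let $a$ be a rational phase. Suppose that $\cE_{s_0}$ is semistable of phase $>a$ (resp. $<a$). Then, for $s$ in a Zariski neighbourhood of $s_0$, all the phases of $\cE_s$ are $>a$ (resp. $<a$).
\end{lem}

\textit{Preuve} of the first assertion: after multiplying $Z$ by an element of $\Q(i)$ and translating the phases, we may assume that $a=0$.

The heart $\cA=\cP((0,1])$ is then noetherian. Indeed, let $E_0\to E_1\to\cdots$ be a chain of epimorphisms in $\cA$. The imaginary part of $Z$ has discrete image, so we may assume that it is constant along the chain. The kernels of $E_0\to E_j$ then lie in $\cP(1)$, and form an increasing chain inside the maximal subobject of $E_0$ of phase $1$. This chain stops, because the real part of $Z$ has discrete image.

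We have $\cE_{s_0}\in\cA[m]$ for some $m\geq0$. Theorem \ref{tap}, applied to $\cE[-m]$, shows that nearby fibres have all their phases $>m$. This proves the first assertion.

For the second, put $E^\vee=R\mathcal Hom(E,\OO_X)$. The formulas
$$Z^\vee(E)=\overline{Z(E^\vee)},\qquad \cP^\vee(\phi)=\cP(-\phi)^\vee$$
define a stability condition with central charge in $\Q(i)$, which has the support property for $E\mapsto v(E^\vee)$. Duality commutes with taking fibres. So it suffices to apply the first assertion to this stability condition, the dual family, and the rational phase $-a$. \hfill $\Box$ \\

\section{Twist functors}

We use two kinds of twists. First, let $X$ be a threefold and let $E$ be a \emph{spherical} object. This means that $E\otimes\omega_X\simeq E$ and $R\Hom(E,E)\simeq\C\oplus\C[-3]$. By \cite{st} there is an autoequivalence $T_E$ with exact triangles
$$R\Hom(E,F)\otimes E\longrightarrow F\longrightarrow T_E(F).$$
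We have $T_E(E)\simeq E[-2]$, and $T_E(F)\simeq F$ when $R\Hom(E,F)=0$. For every symmetry $g$ we have $gT_E(F)\simeq T_{gE}(gF)$.

The second kind is a relative version of the twist along a rational curve.

\begin{df}\label{druled}
A \emph{$(-1,-1)$-family} in $X$ is a smooth closed subvariety $\iota:\Sigma\hookrightarrow X$ of codimension two, with a $\PP^1$-bundle structure $q:\Sigma\to W$, whose normal bundle $\mathcal N$ restricts to $\OO(-1)^{\oplus2}$ on every fibre of $q$.
\end{df}

For such a family put $\Phi=\iota_*q^*:D(W)\to D(X)$, and let $\Psi=q_*\iota^!$ be its right adjoint. The bundle $\iota^*\omega_X$ has degree zero on the fibres, so it is pulled back from $W$. Moreover $Rq_*\OO_\Sigma=\OO_W$ and $Rq_*\mathcal N=0$. Under these conditions, Horja's theorem \cite{ho} provides an autoequivalence $T_\Sigma$ of $D(X)$ with exact triangles
$$\Phi\Psi(F)\longrightarrow F\longrightarrow T_\Sigma(F),$$
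the first arrow being the counit.

\begin{lem}\label{ltwist}
\begin{enumerate}
\item If the support of $F$ is disjoint from $\Sigma$, then $T_\Sigma(F)\simeq F$.
\item There is a line bundle $M_0$ on $W$ such that, for every line bundle $M$ on $W$,
$$T_\Sigma(\Phi(M))\simeq\Phi(M\otimes M_0)[-2].$$
\end{enumerate}
\end{lem}

\textit{Proof:} In (1) we have $\iota^!F=0$.

For (2), the cohomology sheaf of $\iota^!\iota_*q^*M$ in degree $c$ is $q^*M\otimes\bigwedge^c\mathcal N$. For $c=0,1,2$ the derived direct images of these sheaves are $M$, $0$ and $M\otimes M_0[-1]$, where $M_0=R^1q_*\det\mathcal N$ is a line bundle. So the cone of the unit $M\to\Psi\Phi(M)$ is $M\otimes M_0[-3]$. The counit $\Phi\Psi\Phi(M)\to\Phi(M)$ is a retraction of the image of the unit under $\Phi$. Its cone is therefore $\Phi(M\otimes M_0)[-2]$. \hfill $\Box$ \\

The following definition records the only property of twists that we need.

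\begin{df}\label{dind}
Autoequivalences $T_1,\dots,T_r$ of $D(X)$ are \emph{independent twists} if there are non-empty sets $\cS_1,\dots,\cS_r$ of isomorphism classes of non-zero coherent sheaves such that
$$T_i(\cS_i)=\cS_i[-2],\qquad T_j(\cS_i)=\cS_i\quad\text{for }j\neq i.$$
\end{df}

The twists along pairwise orthogonal spherical sheaves $E_1,\dots,E_r$ on a threefold are independent, with $\cS_i=\{E_i\}$. By Lemma \ref{ltwist}, so are the twists along pairwise disjoint $(-1,-1)$-families. In that case $\cS_i$ consists of the sheaves $\Phi_i(M)$, with $M$ a line bundle on the base of the $i$-th family.

\section{Algebraicity of stability conditions}

In this section $k\subset\C$ is a countable algebraically closed subfield, and $X=X_k\otimes_k\C$ for a smooth projective $k$-variety $X_k$. An object of $D(X)$ usually has uncountably many conjugates under $\Aut(\C/k)$. We show that a stability condition has only one.

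\subsection{Conjugate objects}

Let $E$ and $F$ be objects of $D(X)$. The field $\C$ is the filtered union of its finitely generated $k$-subalgebras, and perfect complexes descend along such a union (see \cite[Prop. 3.20]{tt}). So there are a finitely generated $k$-subalgebra $R\subset\C$ and perfect complexes $\cE$, $\cF$ on $X_k\otimes_kR$ whose base changes to $\C$ are $E$ and $F$. After inverting an element we may assume that $R$ is smooth over $k$.

As $k$ is algebraically closed, $S=\Spec(R\otimes_k\C)$ is a smooth irreducible affine variety. We regard $\cE$ and $\cF$ as objects of $D(X\times S)$, and call $(S,\cE,\cF)$ a \emph{spread} of $(E,F)$. The complex points of $S$ are the $k$-algebra homomorphisms $R\to\C$. Each $h\in\Aut(\C/k)$ thus gives a point $s_h=h|_R$, and
$$\cE_{s_h}\simeq E^h,\qquad\cF_{s_h}\simeq F^h.$$

\begin{lem}\label{lspread}
\begin{enumerate}
\item Every non-empty Zariski open subset of $S$ contains a point $s_h$.
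\item Every $h\in\Aut(\C/k)$ is numerically trivial.
\end{enumerate}
\end{lem}

\textit{Proof:} A homomorphism $R\to\C$ is injective when the corresponding point avoids the zero loci of the non-zero elements of $R$. These are countably many proper closed subsets of $S$, so they do not cover a non-empty open subset. An injective homomorphism gives an isomorphism between two countable subfields of $\C$, and such an isomorphism extends to an automorphism of $\C$. This proves (1).

For any $B\in D(X)$ the function $s\mapsto\chi(B,\cE_s)$ is constant, since $S$ is connected. So $\chi(B,E^h)=\chi(B,E)$, which proves (2). \hfill $\Box$ \\

\subsection{Invariance under $\Aut(\C/k)$}

\begin{thm}\label{talg}
The group $\Aut(\C/k)$ acts trivially on $\Stab_\Lambda(X)$.
\end{thm}

\textit{Proof:} By Lemma \ref{lspread} (2) and Proposition \ref{pfix}, it is enough to find one fixed point in each component. By Theorem \ref{tbr} (2), each component contains a point $\sigma$ whose central charge takes its values in $\Q(i)$. We show that such a point is fixed.

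We claim that if $E$ and $F$ are semistable with $\phi(E)>\phi(F)$, then
\begin{equation}\label{evan}
\Hom(E^h,F)=0\qquad\text{for all }h\in\Aut(\C/k).
\end{equation}
Choose a rational phase $a$ with $\phi(F)<a<\phi(E)$, and a spread $(S,\cE,\cF)$ of the pair $(E^h,F)$. The fibre of $\cE$ at $s_{h^{-1}}$ is $E$, and the fibre of $\cF$ at $s_{\mathrm{id}}$ is $F$. By Lemma \ref{lopen}, all the phases of $\cE_s$ are $>a$ on a non-empty open subset of $S$, and all the phases of $\cF_s$ are $<a$ on another. Since $S$ is irreducible these two subsets meet. By Lemma \ref{lspread} (1) their intersection contains a point $s_g$. Hence
$$\Hom((E^h)^g,F^g)=\Hom(\cE_{s_g},\cF_{s_g})=0.$$
As conjugation by $g$ is an equivalence, (\ref{evan}) follows.

Now let $E$ be semistable of phase $\phi$, and let $F'$ and $F''$ be the first and last Harder--Narasimhan factors of $E^h$. There is a non-zero morphism $E^h\to F''$, so $\phi\leq\phi(F'')$ by (\ref{evan}). There is also a non-zero morphism $(F')^{h^{-1}}\to E$, so $\phi(F')\leq\phi$. Thus $E^h$ is semistable of phase $\phi$. Applying this to both $h$ and $h^{-1}$ shows that $h$ preserves the slicing of $\sigma$. It preserves the central charge because it is numerically trivial. \hfill $\Box$ \\

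\section{The disconnectedness theorem}

We can now give the precise form of Theorem \ref{ti}. We say that a smooth quintic threefold $Y\subset\PP^4$, defined over a subfield $K\subset\C$, has \emph{conjugate lines} if its Fano scheme of lines over $K$ is the spectrum of a field and its complex lines are pairwise disjoint. There are then $2875$ lines (see \cite{ha}), and $\Aut(\C/K)$ permutes them transitively.

\begin{thm}\label{tmain}
\begin{enumerate}
\item A very general quintic threefold has conjugate lines. For every quintic $Y$ with conjugate lines, $\Stab(Y)$ has infinitely many components. Moreover, no twist along a line of $Y$ preserves the component containing the stability conditions of \cite{li1}.
\item Let $X$ have dimension $n\geq3$. There are a composition of three blow-ups with smooth centres $\widetilde X\to X$ and a quotient lattice $\Lambda$ of $N(\widetilde X)$ such that $\Stab_\Lambda(\widetilde X)$ has infinitely many components. One can take $\Lambda=N(\widetilde X)$ if $X=\PP^n$, or if $n=3$ and $\Stab(X)\neq\emptyset$.
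\item Let $Y$ be a quintic with conjugate lines, placed in a hyperplane of $\PP^5$, and let $V$ be the blow-up of $\PP^5$ along $Y$. Then $V$ is a Fano variety and $\Stab(V)/\Aut\,D(V)$ is disconnected.
\end{enumerate}
\end{thm}

We take the existence of stability conditions from two theorems of C.~Li.

The first \cite{li1} concerns a smooth quintic $Y$ with hyperplane class $H$. It says that for suitable parameters the double tilt of $\mathrm{Coh}(Y)$ introduced in \cite{bmt,bms} defines a stability condition, with the support property for the vector $(H^{3-j}\mathrm{ch}_j)_{0\leq j\leq3}$. As $Y$ has Picard rank one, this is a point of $\Stab(Y)$. We fix one such point and call it $\sigma_Y$. The two torsion pairs and the central charge are defined using only the category $\mathrm{Coh}(Y)$ and the numbers $H^{3-j}\mathrm{ch}_j$. So $\sigma_Y$ is fixed by every automorphism of $Y$, and by $\Aut(\C/K)$ when $Y$ is defined over $K$. All these symmetries are numerically trivial, since the classes of the $\OO_Y(j)$ span $N(Y)\otimes\Q$.

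The second \cite{li2} says that for every smooth projective variety $X$ there is a quotient lattice $\Lambda$ with $\Stab_\Lambda(X)\neq\emptyset$. We use it only for the general case of (2).

The three assertions are proved in turn below, by means of a single criterion.

\subsection{Separation of components}

Let $T_1,\dots,T_r$ be independent twists of $D(X)$, with $r\geq2$. For a word $w$ in the letters $T_i^{\pm1}$, we write $e_i(w)$ for the sum of the exponents of $T_i$ in $w$.

Let $G$ be a group acting on $D(X)$ by symmetries. We say that $G$ \emph{permutes the $T_i$ transitively} if for each $g\in G$ there is a permutation $\pi_g$ with
$$gT_i(E)\simeq T_{\pi_g(i)}(gE)\qquad\text{for all }i\text{ and }E,$$
and if the $\pi_g$ generate a transitive group.

\begin{prop}\label{pcrit}
Suppose that $G$ acts by numerically trivial symmetries, permutes the $T_i$ transitively, and fixes a point $\sigma\in\Stab_\Lambda(X)$. Let $w$ be a word for which the integers $e_1(w),\dots,e_r(w)$ are not all equal.
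\begin{enumerate}
\item The stability condition $w\sigma$ is not fixed by $G$. In particular it does not lie in the component of $\sigma$.
\item The space $\Stab_\Lambda(X)$ has infinitely many components.
\end{enumerate}
\end{prop}

\textit{Proof:} By transitivity there are $g\in G$ and $i$ such that $e_i(w)\neq e_j(w)$, where $j=\pi_g(i)$. Let $w'$ be the word obtained from $w$ by applying $\pi_g$ to the indices. Then $gw\sigma=w'g\sigma=w'\sigma$.

Suppose that $g$ fixes $w\sigma$. Then the word $u=w^{-1}w'$ fixes $\sigma$, while
$$e_j(u)=e_i(w)-e_j(w)\neq0.$$
Choose a sheaf $E\in\cS_j$. For every integer $m$, the object $u^m(E)$ has the same phases as $E$. By Lemma \ref{lbound}, its cohomology lies in a finite range of degrees independent of $m$. But by Definition \ref{dind}, $u^m(E)$ is a non-zero sheaf placed in degree $2m\,e_j(u)$. This is a contradiction. So $g$ does not fix $w\sigma$, and the rest of (1) follows from Proposition \ref{pfix}.

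The $T_i$ are conjugate under numerically trivial symmetries, so they all induce the same automorphism of $N(X)$. The words $w_m=T_1^mT_2^{-m}$ are therefore numerically trivial, and they act on $\Stab_\Lambda(X)$ by homeomorphisms. If $w_m\sigma$ and $w_l\sigma$ lie in the same component, then $w_l^{-1}w_m\sigma$ lies in the component of $\sigma$. The first two exponent sums of $w_l^{-1}w_m$ are $m-l$ and $l-m$, so $m=l$ by (1). This proves (2). \hfill $\Box$ \\

\begin{rmk}
\emph{Neither this proof nor that of Proposition \ref{pfix} uses the support property. The points $w_m\sigma$ thus remain in distinct components of the space of all locally finite numerical stability conditions considered in \cite{br1}.}
\end{rmk}

\subsection{The quintic threefold}

\begin{lem}\label{llines}
A quintic whose $126$ coefficients are algebraically independent over $\Q$ has conjugate lines over the field they generate. A quintic with rational coefficients has conjugate lines over $\Q$, provided its coefficients lie outside a certain thin subset of $\Q^{126}$.
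\end{lem}

\textit{Preuve} in three steps. Let $I$ be the $\Q$-variety of pairs $(f,\ell)$, where $f$ is a quintic form and $\ell\subset\PP^4$ is a line on which $f$ vanishes. It is a vector bundle of rank $120$ over a Grassmannian of dimension $6$, so it is integral of dimension $126$. The fibres of $I\to\mathbb A^{126}$ are the Fano schemes of lines. This morphism is proper, and generically finite of degree $2875$ (see \cite{ha}). It is therefore a connected finite \'etale covering over a dense open subset $U\subset\mathbb A^{126}_\Q$.

Next, the pairs of distinct lines that meet form a variety of dimension $10$. The union of such a pair is a plane conic, which imposes $11$ independent conditions on quintics. After shrinking $U$, the quintics in $U$ are thus smooth and their lines are pairwise disjoint.

Finally, the fibre of $I$ over the generic point of $U$ is the spectrum of a field, which gives the first assertion. The second is Hilbert's irreducibility theorem (see \cite[Ch. 3]{se}). \hfill $\Box$ \\

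\begin{prop}\label{pquintic}
Let $Y$ be a quintic with conjugate lines $\ell_1,\dots,\ell_{2875}$ over $K$. The hypotheses of Proposition \ref{pcrit} hold for the twists $T_i=T_{\OO_{\ell_i}}$, the group $G=\Aut(\C/K)$ and the point $\sigma_Y\in\Stab(Y)$.
\end{prop}

\textit{Proof:} The Fano scheme is finite and reduced, so the normal bundle of $\ell_i$ has no non-zero section. Since it has rank $2$ and degree $-2$, it is $\OO(-1)^{\oplus2}$. Hence $\OO_{\ell_i}$ is spherical. These sheaves have disjoint supports, so the $T_i$ are independent twists. The group $G$ permutes the sheaves $\OO_{\ell_i}$ transitively, and hence permutes the $T_i$ transitively. We have already seen that $G$ is numerically trivial and fixes $\sigma_Y$. \hfill $\Box$ \\

This proves Theorem \ref{tmain} (1). More precisely, write $T^a=T_1^{a_1}\cdots T_{2875}^{a_{2875}}$ for $a\in\Z^{2875}$. Then $T^a\sigma_Y$ and $T^b\sigma_Y$ lie in different components unless $a-b$ is a multiple of $(1,\dots,1)$.

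\subsection{Blow-ups of an arbitrary variety}

Let $X$ have dimension $n\geq3$. Choose a smooth connected subvariety $W\subset X$ of codimension three whose normal bundle is of the form $L^{\oplus3}$, with $L$ a line bundle. If $n=3$ we take a point, and if $X=\PP^n$ we take a linear subspace. In the other cases we take the intersection of three general members of a very ample linear system.

Let $X_1$ be the blow-up of $X$ along $W$. Its exceptional divisor is $W\times\PP^2$. Choose a countable algebraically closed subfield $k\subset\C$ over which $X$, $W$ and this identification are defined.

Fix $t\in\C\setminus k$. Put $K=k(t^2)$ and $G=\Aut(\C/K)$. Since $t$ is transcendental over $k$, some element of $G$ sends $t$ to $-t$. In $\PP^2$ consider the conic and the line
$$Q=\{y^2=xz\},\qquad\ell=\{z=t^2x\}.$$
Both are defined over $K$ and are isomorphic to $\PP^1$ over $K$. They meet transversally at the two points $p_\pm=(1:\pm t:t^2)$, which $G$ permutes transitively.

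Let $X_2$ be the blow-up of $X_1$ along $W\times Q$. The strict transform $Z'$ of $W\times\ell$ is isomorphic to $W\times\ell$, because the centre cuts out a Cartier divisor on $W\times\ell$. Let $\widetilde X$ be the blow-up of $X_2$ along $Z'$. This is a smooth projective variety defined over $K$.

The inverse image $\Sigma'_\pm\subset X_2$ of $W\times\{p_\pm\}$ is a $\PP^1$-bundle over $W$. Let $\Sigma_\pm\subset\widetilde X$ be its strict transform.

\begin{lem}\label{lfam}
The subvarieties $\Sigma_+$ and $\Sigma_-$ are disjoint $(-1,-1)$-families over $W$.
\end{lem}

\textit{Proof:} They are disjoint because their images in $X_1$ are disjoint. Near a point of $W\times\{p_\pm\}$, choose analytic coordinates $(u_1,\dots,u_n)$ on $X_1$ such that
$$W\times Q=\{u_1=u_2=0\},\qquad W\times\ell=\{u_1=u_3=0\}.$$
Over this neighbourhood, $\Sigma'_\pm$ is the transversal intersection of the exceptional divisor $D_1$ of $X_2\to X_1$ with the divisor $\{u_3=0\}$.

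The subvariety $Z'$ lies in the chart $u_1=u_2u_1'$ of $X_2$. In this chart
$$Z'=\{u_1'=u_3=0\},\qquad\Sigma'_\pm=\{u_2=u_3=0\}.$$
So $Z'$ cuts out a Cartier divisor on $\Sigma'_\pm$, and $\Sigma_\pm\to\Sigma'_\pm$ is an isomorphism.

Let $D_2$ be the exceptional divisor of $\widetilde X\to X_2$. Let $\widetilde D_1$ be the inverse image of $D_1$, and let $D_3$ be the strict transform of $\{u_3=0\}$. Over the preceding chart, $D_3$ lies in the chart $u_3=u_1'u_3'$ of $\widetilde X$, where
$$\widetilde D_1=\{u_2=0\},\quad D_2=\{u_1'=0\},\quad D_3=\{u_3'=0\},\quad\Sigma_\pm=\{u_2=u_3'=0\}.$$
Thus $\Sigma_\pm$ is the transversal intersection of $\widetilde D_1$ and $D_3$.

Let $C$ be a fibre of $\Sigma_\pm\to W$ over our neighbourhood. Then $\widetilde D_1\cdot C=-1$ and $D_2\cdot C=1$. Since $D_2+D_3$ is the divisor of the function $u_3$, we get $D_3\cdot C=-1$. So the normal bundle of $\Sigma_\pm$ restricts to $\OO(-1)^{\oplus2}$ on $C$. \hfill $\Box$ \\

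\begin{prop}\label{pbir}
Suppose that $\Stab_{\Lambda_X}(X)$ and $\Stab_{\Lambda_W}(W)$ are non-empty. Then $\Stab_\Lambda(\widetilde X)$ has infinitely many components, where $\Lambda$ is the quotient $\Lambda_X\oplus\Lambda_W^{\oplus6}$ of $N(\widetilde X)\simeq N(X)\oplus N(W)^{\oplus6}$.
\end{prop}

\textit{Proof:} We apply Orlov's formulas for blow-ups and projective bundles \cite{or}. The first blow-up adds two copies of $D(W)$ to $D(X)$. Each of the other two adds a copy of $D(W\times\PP^1)$, and hence two copies of $D(W)$. We obtain a semiorthogonal decomposition of $D(\widetilde X)$ into one copy of $D(X)$ and six copies of $D(W)$.

The embedding functors are compositions of direct images, inverse images and tensor products by line bundles, all defined over $K$. So they commute with $G$, which acts on $D(X)$ and $D(W)$ as a subgroup of $\Aut(\C/k)$. By Lemma \ref{lspread} (2), $G$ acts trivially on $N(X)$ and $N(W)$, and therefore on $N(\widetilde X)$.

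Choose points of $\Stab_{\Lambda_X}(X)$ and $\Stab_{\Lambda_W}(W)$. They are fixed by $G$, by Theorem \ref{talg}. Proposition \ref{pglue} glues them to a point $\sigma\in\Stab_\Lambda(\widetilde X)$ fixed by $G$.

By Lemma \ref{lfam}, $T_{\Sigma_+}$ and $T_{\Sigma_-}$ are independent twists. The group $G$ permutes the two families $\Sigma_\pm\to W$ transitively. The triangles defining the twists show that it permutes $T_{\Sigma_+}$ and $T_{\Sigma_-}$ in the same way. Proposition \ref{pcrit} now applies. \hfill $\Box$ \\

By \cite{li2}, the hypothesis of Proposition \ref{pbir} always holds for suitable $\Lambda_X$ and $\Lambda_W$. A point has stability conditions for the full numerical lattice. So does a projective space, by Proposition \ref{pglue} applied to Beilinson's exceptional collection. This proves Theorem \ref{tmain} (2).

\subsection{Components modulo autoequivalences}

The components found so far are translates of one another by autoequivalences. To find components that are not, we place $D(Y)$ inside the derived category of a variety with few autoequivalences.

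\begin{prop}\label{pfano}
Let $Y$ and $V$ be as in Theorem \ref{tmain} (3). Then $V$ is Fano, and $\Stab(V)$ has a non-empty proper subset that is open, closed and stable under $\Aut\,D(V)$.
\end{prop}

\textit{Proof:} The Picard group of $V$ is freely generated by the hyperplane class $H$ and the exceptional divisor $D$. The classes $H$ and $5H-D$ are globally generated. The first is trivial on the fibres of $D\to Y$, and the second is trivial on the strict transform of the hyperplane containing $Y$. So they span the nef cone, and their sum $6H-D=-K_V$ is ample.

An automorphism of $V$ permutes these two classes. It cannot exchange them, since $h^0(H)=6<h^0(5H-D)$. It therefore comes from an automorphism of $\PP^5$ preserving $Y$.

Let $K$ be a field over which $Y$ has conjugate lines. Let $G$ be the group of automorphisms of the scheme $V$ generated by $\Aut(V)$ and $\Aut(\C/K)$. By \cite{or}, $D(V)$ has a semiorthogonal decomposition consisting of a copy of $D(Y)$ and the exceptional line bundles $\OO_V(jH)$, for $0\leq j\leq5$. Every element of $G$ fixes these line bundles up to isomorphism. It acts on the copy of $D(Y)$ through a possibly semilinear automorphism of $Y$ preserving $\OO_Y(1)$. Hence $G$ is numerically trivial on $D(V)$, and it fixes $\sigma_Y$.

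Let $\Omega\subset\Stab(V)$ be the fixed locus of $G$. By Proposition \ref{pfix} it is a union of components of a manifold, so it is open and closed. Using Proposition \ref{pglue}, glue $\sigma_Y$ with any stability conditions on the six other components. The result lies in $\Omega$. Now do the same with $T_1\sigma_Y$ in place of $\sigma_Y$, where $T_1$ is the twist along a line of $Y$. By Propositions \ref{pcrit} (1) and \ref{pquintic}, $T_1\sigma_Y$ is not fixed by $\Aut(\C/K)$. So the result does not lie in $\Omega$.

Since $V$ is Fano, $\Aut\,D(V)$ is generated by $\Aut(V)$, the shift, and the tensor products by line bundles (see \cite{bo}). The group $\Aut(V)$ fixes $\Omega$ pointwise. The other generators commute with $G$ on isomorphism classes of objects, because $G$ acts trivially on the Picard group. So they preserve $\Omega$ too. \hfill $\Box$ \\

The images of $\Omega$ and of its complement are disjoint non-empty open subsets covering $\Stab(V)/\Aut\,D(V)$. This completes the proof of Theorem \ref{tmain}.

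\begin{appendix}

\section{Torsion line bundles}

Tensoring by a line bundle in $\mathrm{Pic}^0(X)$ fixes every point of $\Stab(X)$ (see \cite[\S 3.5]{po}). We show here that this fails for numerically trivial line bundles in general.

Let $Y$ be the Fermat quintic, and let $\mu_5$ act on it by $x_j\mapsto\zeta^jx_j$, for $0\leq j\leq4$. This action is free, and it preserves the holomorphic $3$-form. Let $\pi:Y\to X$ be the quotient. Then $\omega_X$ is trivial and $\pi_*\OO_Y=\bigoplus_{j=0}^4L^j$, where $L$ is a line bundle of order five with $\pi^*L\simeq\OO_Y$.

\begin{prop}\label{ptors}
The functor $-\otimes L$ fixes a point $\sigma\in\Stab(X)$ and does not fix $T_{\OO_X}\sigma$. The twist $T_{\OO_X}$ does not preserve the component of $\sigma$, and $\Stab(X)$ has infinitely many components.
\end{prop}

\textit{Proof:} The stability condition $\sigma_Y=(Z_Y,\cP_Y)$ is $\mu_5$-invariant. By descent of invariant stability conditions (see \cite[\S 2.2]{po} and \cite{mms}), the formulas
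$$Z=Z_Y\circ\pi^*,\qquad\cP(\phi)=\{E\ :\ \pi^*E\in\cP_Y(\phi)\}$$
define a stability condition $\sigma$ on $X$. The map $\pi^*:N(X)\to N(Y)$ is injective, since $\pi_*\pi^*$ is multiplication by $5$ on $N(X)$. So the support property of $\sigma_Y$ gives $\sigma\in\Stab(X)$. Tensoring by $L$ is numerically trivial, and it fixes $\sigma$ because $\pi^*L$ is trivial.

The group $\mu_5$ acts trivially on $R\Gamma(Y,\OO_Y)\simeq\C\oplus\C[-3]$. Hence $R\Gamma(X,\OO_X)\simeq\C\oplus\C[-3]$, and $R\Gamma(X,L^j)=0$ for $1\leq j\leq4$. The five sheaves $L^j$ are thus spherical and pairwise orthogonal, and $-\otimes L$ permutes them cyclically. All the assertions now follow from Proposition \ref{pcrit}, with $G$ generated by $-\otimes L$. \hfill $\Box$ \\

\section{Gluing of stability conditions}

The statement below is a simple case of the gluing construction of Collins and Polishchuk \cite{cp}. We give the proof because we need the support property and the explicit form of the slicing.

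Consider a semiorthogonal decomposition
$$D(X)=\langle\Phi_1D(Y_1),\dots,\Phi_sD(Y_s)\rangle,$$
where the $\Phi_i$ are fully faithful Fourier--Mukai functors, and where there is no non-zero morphism from the $j$-th component to the $i$-th for $j>i$. It induces an isomorphism $N(X)\simeq\bigoplus_iN(Y_i)$.

\begin{prop}\label{pglue}
Let $\sigma_i=(Z_i,\cP_i)\in\Stab_{\Lambda_i}(Y_i)$, and put $\Lambda=\bigoplus_i\Lambda_i$. There are even integers $m_i$ such that
$$Z=\sum_iZ_i,\qquad\cP(\phi)=\bigoplus_i\Phi_i(\cP_i(\phi))[m_i]$$
define a point $\sigma\in\Stab_\Lambda(X)$. Moreover, let $g$ and $g_i$ be symmetries of $D(X)$ and of $D(Y_i)$ with $g\Phi_i\simeq\Phi_ig_i$ for all $i$. Then $g$ fixes $\sigma$ if and only if each $g_i$ fixes $\sigma_i$.
\end{prop}

\textit{Proof:} Put $\cA_i=\cP_i((0,1])$. Fourier--Mukai functors have finite cohomological amplitude. So, by Lemma \ref{lbound}, there is an integer $m\geq0$ such that all objects of all the $\Phi_i(\cA_i)$ have their cohomology sheaves in degrees $[-m,m]$. Then
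$$\Hom(\Phi_i(\cA_i),\Phi_j(\cA_j)[p])=0\qquad\text{for }p<-2m.$$
Put $m_i=-i(2m+2)$ and $\mathcal B_i=\Phi_i(\cA_i)[m_i]$. We obtain
$$\Hom(\mathcal B_i,\mathcal B_j[p])=0\qquad\text{for }i\neq j\text{ and }p\leq1.$$
For $i<j$ this follows from the choice of the $m_i$, and for $i>j$ from semiorthogonality.

By the vanishing for $p\leq0$, the t-structures glue: the extension closure $\cA$ of the $\mathcal B_i$ is the heart of a bounded t-structure on $D(X)$ (see \cite[Lem. 2.1]{cp}). By the vanishing for $p=0$ and $p=1$, the abelian category $\cA$ is the direct sum of the $\mathcal B_i$.

It follows that $Z$ is a stability function on $\cA$. Its semistable objects of phase $\phi$ are the direct sums of semistable objects of phase $\phi$ in the $\mathcal B_i$. Harder--Narasimhan filtrations are obtained by taking the direct sums of those of the summands, indexed by phase. This gives a stability condition with the stated slicing.

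Give $\Lambda$ the sum of the norms of the $\Lambda_i$, and let $C$ be a support constant for all the $\sigma_i$. If $E=\bigoplus_i\Phi_i(E_i)[m_i]$ is semistable, the non-zero $Z_i(E_i)$ all have the same argument. Therefore
$$\|v(E)\|=\sum_i\|v_i(E_i)\|\leq C\sum_i|Z_i(E_i)|=C|Z(E)|,$$
and $\sigma\in\Stab_\Lambda(X)$.

For the last assertion, the formulas show that $g$ fixes $\sigma$ if each $g_i$ fixes $\sigma_i$. Conversely, $Z_i=Z\circ\Phi_i$, and $\cP_i(\phi)$ consists of the objects $E$ with $\Phi_i(E)[m_i]\in\cP(\phi)$. So $g_i$ fixes $\sigma_i$ whenever $g$ fixes $\sigma$. \hfill $\Box$ \\

\end{appendix}

\begin{thebibliography}{99}

\bibitem[Ab-Po]{ap} D. Abramovich, A. Polishchuk, \textit{Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. \textbf{590} (2006), 89--130.

\bibitem[Ba]{ba} A. Bayer, \textit{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019), 1597--1613.

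\bibitem[B-M-S]{bms} A. Bayer, E. Macr\`\i, P. Stellari, \textit{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016), 869--933.

\bibitem[B-M-T]{bmt} A. Bayer, E. Macr\`\i, Y. Toda, \textit{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014), 117--163.

\bibitem[Be]{be} A. Beilinson, \textit{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem[Bo-Or]{bo} A. Bondal, D. Orlov, \textit{Reconstruction of a variety from the derived category and groups of autoequivalences}, Compositio Math. \textbf{125} (2001), 327--344.

\bibitem[Br1]{br1} T. Bridgeland, \textit{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem[Br2]{br2} T. Bridgeland, \textit{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008), 241--291.

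\bibitem[C-H-S]{chs} W. Chang, F. Haiden, S. Schroll, \textit{Braid group actions on branched coverings and full exceptional sequences}, arXiv:2301.04398.

\bibitem[Co-Po]{cp} J. Collins, A. Polishchuk, \textit{Gluing stability conditions}, Adv. Theor. Math. Phys. \textbf{14} (2010), 563--607.

\bibitem[De]{de} H. Dell, \textit{Stability conditions on free abelian quotients}, arXiv:2307.00815.

\bibitem[Ha]{ha} J. Harris, \textit{Galois groups of enumerative problems}, Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem[Ho]{ho} R. P. Horja, \textit{Derived category automorphisms from mirror symmetry}, Duke Math. J. \textbf{127} (2005), 1--34.

\bibitem[H-M-S]{hms} D. Huybrechts, E. Macr\`\i, P. Stellari, \textit{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008), 134--162.

\bibitem[Li1]{li1} C. Li, \textit{On stability conditions for the quintic threefold}, Invent. Math. \textbf{218} (2019), 301--340.

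\bibitem[Li2]{li2} C. Li, \textit{Existence of stability conditions on every projective manifold}, preprint (2026), arXiv:2601.22994.

\bibitem[Ma]{ma} E. Macr\`\i, \textit{Stability conditions on curves}, Math. Res. Lett. \textbf{14} (2007), 657--672.

\bibitem[M-M-S]{mms} E. Macr\`\i, S. Mehrotra, P. Stellari, \textit{Inducing stability conditions}, J. Algebraic Geom. \textbf{18} (2009), 605--649.

\bibitem[Me-Pa]{mp} S. Meinhardt, H. Partsch, \textit{Quotient categories, stability conditions, and birational geometry}, Geom. Dedicata \textbf{173} (2014), 365--392.

\bibitem[Ok]{ok} S. Okada, \textit{Stability manifold of $\PP^1$}, J. Algebraic Geom. \textbf{15} (2006), 487--505.

\bibitem[Or]{or} D. Orlov, \textit{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 133--141.

\bibitem[Po]{po} A. Polishchuk, \textit{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007), 109--134.

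\bibitem[Qi-Wo]{qw} Y. Qiu, J. Woolf, \textit{Contractible stability spaces and faithful braid group actions}, Geom. Topol. \textbf{22} (2018), 3701--3760.

\bibitem[Se-Th]{st} P. Seidel, R. Thomas, \textit{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem[Se]{se} J.-P. Serre, \textit{Topics in Galois theory}, Jones and Bartlett, Boston, 1992.

\bibitem[So]{so} P. Sosna, \textit{Stability conditions under change of base field}, Math. Nachr. \textbf{285} (2012), 364--376.

\bibitem[Th-Tr]{tt} R. Thomason, T. Trobaugh, \textit{Higher algebraic K-theory of schemes and of derived categories}, in The Grothendieck Festschrift III, Progr. Math. \textbf{88}, Birkh\"auser, 1990, 247--435.

\end{thebibliography}
\end{document}
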